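\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Soliton resolution for nonlinear Schr\"odinger equations on the line with a generic nonlinearity and arbitrary finite energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonlinear Schr\"odinger equations on the line whose potential energy density is a smooth function of $|q|^2$, of a Gaussian average of $|q|^2$, and of the derivative of this average. These equations are Hamiltonian and Galilean invariant, and they include the focusing cubic equation. For a dense $G_\delta$ set of nonlinearities we prove soliton resolution for \emph{all} data in $H^1(\R)$:
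\[
q(t)=\sum_i S_i^t+r(t),\qquad \|r(t)\|_{L^\infty}\to0\quad\text{as } t\to\pm\infty,
\]
where the $S_i^t$ are decoupled solitary waves. No smallness, symmetry, weighted decay or spectral condition is imposed on the data, and $t$ is not restricted to a sequence. The proof does not use integrability. We first show, for every nonlinearity in the class, that each limit profile of a solution carries all of its mass at one velocity. We then show that for a generic nonlinearity such a profile is a single solitary wave. In particular, the breathers and high-order pole solitons of the cubic equation have no counterpart for generic nearby equations.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the behavior for large $t$ of solutions to the nonlinear Schr\"odinger (NLS) equation
\begin{align}
&iq_t+\tfrac12q_{xx}+V_K[q]\,q=0,\label{nls}\\
&q(0,x)=q_0(x)\in H^1(\R).\label{data}
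\end{align}
Fix $\ell>0$, as small as desired, and put
\[
w(x)=\frac{e^{-x^2/\ell^2}}{\ell\sqrt\pi},\qquad \rho=|q|^2,\qquad \theta=w*\rho .
\]
For a real function $K(\rho,y_1,y_2)$, the potential in \eqref{nls} is the variational derivative of $\int K(\rho,\theta,\theta_x)\,dx$ with respect to $\rho$:
\begin{equation}\label{V}
V_K[q]=K_\rho+w*K_{y_1}-w'*K_{y_2},
\end{equation}
with the derivatives of $K$ evaluated at $(\rho,\theta,\theta_x)$. The choice $K=\rho^2/2$ gives the focusing cubic NLS equation, and $K=K(\rho)$ gives the usual local models. Gaussian averages of the intensity are a standard description of nonlocal optical media \cite{KBRW}. For every $K$ the equation is invariant under phase rotations, translations and the Galilean boosts $q\mapsto e^{i(cx-c^2t/2)}q(t,x-ct)$. A \emph{solitary wave} of velocity $c$ is a solution
\begin{equation}\label{sol}
e^{i(\vartheta+cx+(\omega-c^2/2)t)}Q(x-ct),\qquad \tfrac12Q''+V_K[Q]Q=\omega Q,
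\end{equation}
with $Q\in H^2(\R)$ real and nonzero. The soliton resolution conjecture predicts that solutions eventually split into such waves and a decaying remainder.

The cubic equation was integrated by Zakharov and Shabat \cite{ZS}. Building on the steepest descent method of Deift and Zhou \cite{DZ}, Borghese, Jenkins and McLaughlin \cite{BJM} obtained its asymptotics in space-time cones for weighted data with finitely many simple eigenvalues and no spectral singularities. Wang, Chen and Fan \cite{WCF} extended this description to double eigenvalues. The coherent part in these results need not consist of freely moving solitary waves. Eigenvalues with equal real parts produce breathers \cite{SY}, and multiple eigenvalues produce groups that separate only logarithmically \cite{ZS,Sch}. Resolution theorems are known for other integrable models, such as the derivative NLS equation \cite{JLPS} and the Benjamin--Ono equation \cite{GGM}.

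Without integrability, the conjecture has been proved for energy critical wave equations and wave maps under symmetry assumptions \cite{DKM,JL}. Much less is known for Schr\"odinger equations. Deift and Zhou \cite{DZ2} treated perturbations of the defocusing cubic equation, which has no solitons. Asymptotic stability theorems such as \cite{CG,Mar} concern data close to one solitary wave. For large data, Tao \cite{Tao1,Tao2} and Liu and Soffer \cite{LS} separated a free wave from a localized or weakly localized part in higher dimensions; see also the recent work of Hassell, Jia and Wu \cite{HJW} on scattering in cones. The main difficulty is to identify the localized part. Komech conjectured that it consists of solitary waves for \emph{generic} equations with a given symmetry group, and this has been verified for models such as a field coupled to a point oscillator \cite{KK}. Sigal \cite{Sig} studied the related instability of periodic and quasiperiodic solutions under generic perturbations. We know of no large data resolution theorem for a non-integrable, translation invariant NLS equation with solitons.

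The results of \cite{BJM,WCF} thus raise two questions. Does resolution survive the loss of integrability? Do breathers and high-order pole solitons survive it? We answer both for generic $K$. Theorem \ref{main} states that every $H^1$ solution resolves into solitary waves as $t\to\pm\infty$. Theorem \ref{liouville} states that solitary waves are the only nonzero solutions whose whole mass travels at one asymptotic velocity in both time directions. The genericity concerns the equation alone, and some restriction on $K$ is necessary because of the cubic breathers. The scope of the theorems is discussed in Remark \ref{scope}.

The proof has two ingredients. The first is a convexity property, at large scales, of the function $\int|x-x'|\rho(t,x')\,dx'$. Related functionals occur in \cite{PV,Ser}, where a positive stress provides the sign. The stress has no sign in the focusing case. We use a sup-convolution, as in the theory of viscosity solutions \cite{CIL}, to evaluate it only where the density is low. This step applies to every $K$, including all mass subcritical powers. The second ingredient is a construction of nonlinearities with tiny ripples along a dense family of hypersurfaces. A profile that changes shape becomes tangent to one of them and then emits a short pulse of fast radiation. A Baire argument combines the two.

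Section 2 collects the conservation laws. Section 3 constructs asymptotic velocities and shows that limit profiles do not radiate. Section 4 proves regularity for such profiles, and Section 5 constructs the rippled nonlinearities. The main theorems are stated and proved in Section 6.

\section{The conservation laws and solitary waves}

Fix $\gamma>1$. Let $\X^n$ be the Banach space of real $C^n$ functions $K$ on $(0,\infty)\times\R^2$ for which each quotient
\[
\frac{|\rho^a\partial_\rho^a\partial_y^bK(\rho,y)|}{\rho^\gamma(1+\rho)^{3-\gamma}},\qquad a+|b|\le n,
\]
is bounded and tends to zero, uniformly in $y$, as $\rho\to0$ and as $\rho\to\infty$. The norm $\|K\|_n$ is the largest supremum of these quotients. Our space of nonlinearities is the Fr\'echet space $\X=\bigcap_n\X^n$. It contains $\rho^p$ for $\gamma<p<3$, and hence the cubic equation when $\gamma<2$.

In Sections 2 and 3 we assume only $K\in\X^2$. The map $q\mapsto V_K[q]q$ sends bounded sets of $H^1$ to bounded sets of $H^1$ and is Lipschitz on them in the $L^2$ norm. The standard theory \cite[Section 3.3]{Caz} gives a local solution in $C_tH^1$, unique in $L^\infty_tH^1$, which conserves the mass and the energy
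\[
\mathcal E=\int\Big(\tfrac12|q_x|^2-K(\rho,\theta,\theta_x)\Big)dx .
\]
We have $|K|\le\epsilon\rho^3+C_\epsilon\rho$ for every $\epsilon>0$, and $\|q\|_6^6\le C\|q\|_2^4\|q_x\|_2^2$. Hence all solutions are global and bounded in $H^1$. We write $E$ for a bound on $\sup_t\|q(t)\|_{H^1}$.

\begin{lemma}\label{compact}
Let $K_n\to K$ in $\X^2$, and let $v_n$ be solutions for $K_n$ with $v_n(0)$ bounded in $H^1$. Then $v_n$ is bounded in $L^\infty(\R;H^1)$. A subsequence converges to a solution $v$ for $K$, locally uniformly in $(t,x)$ and weakly in $H^1$ at each time.
\end{lemma}
\begin{proof}
The energy bound above is uniform in $n$, and the equation bounds $\partial_tv_n$ in $H^{-1}$. The Arzel\`a--Ascoli theorem gives the convergence. By dominated convergence, $V_{K_n}[v_n]\to V_K[v]$ pointwise and boundedly.
\end{proof}

We denote this convergence by $v_n\to v$. Put $j=\operatorname{Im}(\bar qq_x)$, $w_1=w$ and $w_2=w'$.

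\begin{lemma}\label{laws}
Every solution satisfies
\begin{equation}\label{cons}
\rho_t+j_x=0,\qquad j_t+T_x=0,\qquad T=|q_x|^2-\tfrac14\rho_{xx}-\Pi,
\end{equation}
where
\[
\Pi=\rho K_\rho-K-\sum_{a=1}^2\int_\R\int_0^1zw_a'(z)\,K_{y_a}(x+sz)\,\rho(x+sz-z)\,ds\,dz .
\]
Moreover $|\Pi|\le C\,\mu*\rho^\gamma$, where $C=C(E,\|K\|_1)$ and $\mu$ is a fixed finite positive measure with $\mu(\{|z|>h\})\le Ce^{-h}$.
\end{lemma}
\begin{proof}
A direct computation gives the first law and $j_t+(|q_x|^2-\frac14\rho_{xx})_x=\rho V_x$, where $V=V_K[q]$. It is justified by mollification, because $Vq\in L^\infty_tH^1$. By \eqref{V} and the chain rule,
\[
\rho V_x=(\rho K_\rho-K)_x+\sum_a\int w_a'(z)\big[K_{y_a}(x)\rho(x-z)-K_{y_a}(x+z)\rho(x)\big]dz=\Pi_x .
\]
The bound follows since $\rho$ is bounded and $|K|+|\rho K_\rho|+|K_y|\le C\rho^\gamma$.
\end{proof}

In particular $\int j\,dx$ is conserved. Since $\|j\|_1\le E^2$, the first law also gives
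\begin{equation}\label{tight}
\int_{|x|>R}\rho(t)\,dx\le\int_{|x|>R/2}\rho(0)\,dx+\frac{2E^2|t|}{R}.
\end{equation}

We shall recognize solitary waves through the Galilean invariant quantity
\begin{equation}\label{W}
W=\theta_{xt}\theta_x-\theta_{xx}\theta_t,\qquad\text{where }\ \theta_t=-w'*j .
\end{equation}
It is real analytic in $x$, and its value at a point is continuous under the convergence of Lemma \ref{compact}.

\begin{lemma}\label{criterion}
A nonzero solution $v$ with $W\equiv0$ is a solitary wave.
\end{lemma}
\begin{proof}
At each time $\theta_x$ and $\theta_t$ are analytic, their Wronskian vanishes, and $\theta_x\not\equiv0$. Hence $\theta_t=-c(t)\theta_x$, that is, $w'*(j-c(t)\rho)=0$. Taking Fourier transforms gives $j=c(t)\rho$. Conservation of mass and momentum shows that $c$ is constant. After a boost we have $j=0$, so that $\rho$ and $V=V_K[v]$ do not depend on $t$.

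On each component $J$ of $\{\rho>0\}$ the phase of $v$ is independent of $x$. The equation then gives $v(t)=e^{i\omega_Jt}v(0)$ on $J$ for some real $\omega_J$. Fix one of these values $\omega$. The time averages of $e^{-i\omega t}v(t)$ converge to the restriction of $v(0)$ to the components with $\omega_J=\omega$. By the mean ergodic theorem, this restriction is an eigenfunction of $\frac12\partial_x^2+V$. An eigenfunction cannot vanish on an interval, so $\omega_J=\omega$ for all $J$. Eigenvalues on the line are simple, so $v(0)$ is real up to a constant phase.
\end{proof}

\section{Asymptotic velocities and non-radiating solutions}

\subsection{Convexity of the mass potential at large scales}

For a solution $q$, define $U\in C^1(\R^2)$ by $U(0,0)=0$ and
\[
U_x=\int\sgn(x-x')\rho(t,x')\,dx',\qquad U_t=-\int\sgn(x-x')j(t,x')\,dx' .
\]
These equations are compatible by \eqref{cons}. We have $|U_x|,|U_t|\le E^2$ and
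\begin{equation}\label{hess}
U_{xx}=2\rho,\qquad U_{xt}=-2j,\qquad U_{tt}=2T .
\end{equation}
Fix an even function $0\le\kappa\in C_c^\infty(-1,1)$ of integral one. Put $\kappa_h=h^{-1}\kappa(\cdot/h)$ and $U_h=\kappa_h*_xU$. Then $U_h\in C^2(\R^2)$ and $|U_h-U|\le E^2h$.

\begin{proposition}\label{convex}
There is $\beta=\beta(\gamma)\in(0,1)$ such that $f(t)=U(t,ct)$ satisfies
\begin{equation}\label{slope}
\frac{f(t\pm L)-f(t)}{L}\le\frac{f(t\pm L')-f(t)}{L'}+CL^{\beta-1}
\end{equation}
for all $t\in\R$ and $1\le L\le L'$. The constant depends only on upper bounds for $E$, $\|K\|_1$ and $|c|$.
\end{proposition}
\begin{proof}
The function $U(t,x+ct)$ is the potential of a boosted solution, so we may take $c=0$. For $h\ge1$ set
\[
\phi(t)=\max_x\Big(U_h(t,x)-\frac{x^2}{h^2}\Big).
\]
Since $U$ is Lipschitz, the maximum is attained, $\phi$ is continuous and $|\phi-f|\le Ch^2$.

Let $x_*$ be a maximizer at time $t_*$. Comparison with the points $x_*\pm8h$ gives
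\[
U_h(t_*,x_*+8h)+U_h(t_*,x_*-8h)-2U_h(t_*,x_*)\le128 .
\]
The left side equals $2\int(8h-|z|)_+(\kappa_h*\rho)(t_*,x_*+z)\,dz$. Therefore
\[
\int_{|x-x_*|\le3h}\rho(t_*,x)\,dx\le\frac{16}{h}.
\]
Since $|\rho_x|\le2|q||q_x|$, it follows that $\rho\le Ch^{-1/2}$ on this interval. At $(t_*,x_*)$, Lemma \ref{laws} now gives
\[
|\kappa_h*\rho_{xx}|\le Ch^{-4},\qquad |\kappa_h*\Pi|\le Ch^{-2-(\gamma-1)/2}+Ce^{-h}.
\]
We drop the nonnegative term $|q_x|^2$ in $T$ and obtain
\[
\partial_t^2U_h(t_*,x_*)\ge-\lambda,\qquad \lambda=Ch^{-2-\epsilon},\quad \epsilon=\min\{2,(\gamma-1)/2\}.
\]
Thus at every point $\phi$ is touched from below by a $C^2$ function whose second derivative there is at least $-\lambda$. The sum of $\phi+\lambda t^2$ and an affine function therefore has no local maximum. This means that $\phi+\lambda t^2$ is convex.

For $L\le L'\le2L$ we conclude that
\[
f(t\pm L)-f(t)\le\frac L{L'}\big(f(t\pm L')-f(t)\big)+C\big(h^2+L^2h^{-2-\epsilon}\big).
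\]
The choice $h=L^{2/(4+\epsilon)}$ gives \eqref{slope} in this range, with $\beta=4/(4+\epsilon)$. For larger $L'$ we pass through $2L,4L,\dots$ and sum a geometric series.
\end{proof}

\begin{proposition}\label{velocity}
As $t\to\pm\infty$, the measures $|t|\rho(t,ct)\,dc$ converge weakly to measures $\nu_\pm$ of total mass $\|q_0\|_2^2$. Locally uniformly in $c$,
\begin{equation}\label{Ups}
\lim_{t\to\pm\infty}\frac{U(t,ct)}{|t|}=\Upsilon_\pm(c):=\int|c-c'|\,d\nu_\pm(c').
\end{equation}
\end{proposition}
\begin{proof}
In \eqref{slope} with $t=0$, take the lower limit in $L'$ and then the upper limit in $L$. This shows that the limit on the left of \eqref{Ups} exists. It is locally uniform because $U$ is Lipschitz. Differentiating twice in $c$ gives convergence of the measures. No mass is lost, by \eqref{tight}, which also gives
\begin{equation}\label{tail}
\nu_\pm(\{|c|>R\})\le2E^2/R .
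\end{equation}
To identify the limit we may take $c=0$. Test the first law in \eqref{cons} against $\min(|x|,R|t|)$ between the times $0$ and $t$. On this time interval, \eqref{tight} bounds the integral of $|j|$ over $|x|>R|t|$ by $CR^{-1/2}+o(1)$. Hence
\[
\frac{U(t,0)}{|t|}=\int\min\Big(\frac{|x|}{|t|},R\Big)\rho(t,x)\,dx+O(R^{-1/2})+o(1).
\]
Let $t\to\pm\infty$ and then $R\to\infty$.
\end{proof}

\subsection{The limit profiles}

A solution $v$ is called \emph{non-radiating with velocity $c$} if both of its measures $\nu_\pm$ are concentrated at $c$. Equivalently,
\begin{equation}\label{nonrad}
\lim_{|t|\to\infty}\int_{|x-ct|>\epsilon|t|}|v(t,x)|^2dx=0\qquad\text{for every }\epsilon>0 .
\end{equation}
A \emph{limit profile} of $q$ is a nonzero limit of $q(t_n+\cdot,x_n+\cdot)$ with $t_n\to+\infty$.

\begin{proposition}\label{profiles}
\begin{itemize}
\item[(a)] If the solutions $v_n$ in Lemma \ref{compact} are non-radiating and $v_n\to v\ne0$, then $v$ is non-radiating.
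\item[(b)] Every limit profile of a solution $q$ is non-radiating. Its velocity is $\lim x_n/t_n$, and it is an atom of the measure $\nu_+$ of $q$.
\end{itemize}
\end{proposition}
\begin{proof}
For a solution $v$ with potential $U$, put
\[
D_L(v,c)=U_1(L,cL)+U_1(-L,-cL)-2U_1(0,0).
\]
By \eqref{Ups}, $D_L/L\to\Upsilon_+(c)+\Upsilon_-(c)$. So $v$ is non-radiating with velocity $c$ whenever
\begin{equation}\label{DL}
D_L(v,c)\le CL^\beta\qquad\text{for all }L\ge1 .
\end{equation}
By \eqref{hess},
\[
D_L(v,c)=2\iint(L-|t|)_+\,\kappa(x-ct)\Big(|v_x-icv|^2-\tfrac14\rho_{xx}-\Pi\Big)dx\,dt .
\]
When $v_n\to v$ and $c_n\to c$, the first term is lower semicontinuous and the other two converge. Hence $D_L(v,c)\le\liminf D_L(v_n,c_n)$.

(a) The masses of $v_n$ are eventually bounded below, so their velocities $c_n$ are bounded by \eqref{tail}. Assume $c_n\to c$. Letting $L'\to\infty$ in \eqref{slope} gives \eqref{DL} for $(v_n,c_n)$ with a uniform constant. It therefore holds for $(v,c)$.

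(b) Let $v_n=q(t_n+\cdot,x_n+\cdot)\to v\neq0$. A fixed amount of the mass of $q(t_n)$ lies within bounded distance of $x_n$. By \eqref{tight}, $c_n=x_n/t_n$ is bounded. Pass to a subsequence with $c_n\to c$. Then $c$ is an atom of $\nu_+$.

Let $U$ be the potential of $q$, and apply \eqref{slope} to $f_n(t)=U(t,c_nt)$ with $t=L'=t_n$. Adding the inequalities for the two signs gives
\[
\frac{D_L(v_n,c_n)}{L}\le\frac{f_n(2t_n)-2f_n(t_n)}{t_n}+CL^{\beta-1}.
\]
The first term on the right tends to $2\Upsilon_+(c)-2\Upsilon_+(c)=0$. This proves \eqref{DL} for $(v,c)$. Since $v$ determines $c$, the whole sequence $c_n$ converges.
\end{proof}

\section{Regularity of non-radiating solutions}

In this section $k\ge10$, the function $K\in\X^k$ vanishes for $\rho\le\delta$, and $v\neq0$ is a fixed non-radiating solution of velocity zero. Constants may depend on $v$, $\delta$ and the cutoff functions below. For any $G\in\X^2$ vanishing for $\rho\le\delta$ we write $F_G=V_G[v]v$, which is linear in $G$. With $F=F_K$, the equation reads
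\[
\mathcal Lv=-F,\qquad \mathcal L=i\partial_t+\tfrac12\partial_x^2 .
\]
If $\rho(t,x)\ge\delta$, the mass of $v(t)$ in $[x-1,x+1]$ is bounded below. Thus \eqref{nonrad} and \eqref{tight} provide $R$ such that
\begin{equation}\label{cone}
\{\rho\ge\delta\}\subset\{|x|\le R+|t|\},\qquad |F_G|\le C\|G\|_1\,e^{-(|x|-R-|t|)_+}.
\end{equation}

\subsection{Localization of the Duhamel formula}

Cutoffs $\zeta\in C_c^\infty(\R)$ are functions of $t$. We write $\zeta\prec\tilde\zeta$ if $\tilde\zeta=1$ near $\supp\zeta$. Put
\[
\mathcal Rf(t)=i\int_{-\infty}^te^{i(t-s)\partial_x^2/2}f(s)\,ds,\qquad\text{so that }\ \mathcal L\mathcal Rf=-f .
\]
For $b\in C_c^\infty(\R\setminus\{0\})$ we use the free waves
\begin{equation}\label{Psi}
\Psi(t,x)=\int b(\xi)e^{ix\xi-it\xi^2/2}d\xi,\qquad \Psi_M(t,x)=M\Psi(M^2t,Mx).
\end{equation}

\begin{proposition}\label{duhamel}
Let $\zeta\prec\tilde\zeta$, $t_0\in\supp\zeta$ and $x_0\in\R$.
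\begin{itemize}
\item[(a)] For every $n$, as $M\to\infty$,
\[
\iint\tilde\zeta F\,\overline{\Psi_M(t-t_0,x-x_0)}\,dx\,dt=O(M^{-n}).
\]
\item[(b)] The function $u=v-\mathcal R(\tilde\zeta F)$ satisfies $|\partial_t^au|\le C_a\jb{x}^{C_a}$ on $\supp\zeta\times\R$ for every $a$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $\psi=\Psi_M(t-t_0,x-x_0)$. On the support of $1-\tilde\zeta$ we have $|t-t_0|\ge c\jb t$. By nonstationary phase, there is $c'>0$ such that on this support
\[
|\psi|\le C_n(M\jb t)^{-n}+CM\,\mathbf 1_{\{|x_0|>c'M\jb t\}}+CM\,\mathbf 1_{\{|x|>c'M\jb t\}} .
\]
By \eqref{cone}, $\int|F|\,dx\le C\jb t$. For large $M$, the last term is supported where $F$ is exponentially small. Hence, for $M\ge M_0$ and all $n$,
\begin{equation}\label{far}
\iint|1-\tilde\zeta|\,|F|\,|\psi|\,dx\,dt\le C_nM^{-n}\jb{x_0}^{n+3}.
\end{equation}
Next, $\frac d{dt}\int v\bar\psi\,dx=i\int F\bar\psi\,dx$. Also $\int v\bar\psi\,dx\to0$ as $t\to\pm\infty$. Indeed, $\psi$ decays rapidly on $|x|\le\epsilon|t|$ for small $\epsilon$, and \eqref{nonrad} applies elsewhere. So $\iint F\bar\psi=0$, and (a) follows from \eqref{far}.

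Integrating only up to $t_0$ gives
\[
\int u(t_0)\overline{\psi(t_0)}\,dx=i\int_{-\infty}^{t_0}\!\int(1-\tilde\zeta)F\bar\psi\,dx\,dt .
\]
For a suitable $b$, the left side is the value at $(t_0,x_0)$ of the Littlewood--Paley piece of $u$ at spatial frequency $M$. Near $\supp\zeta$ the function $u$ is an $L^2$ free wave. Thus $\partial_t^a$ only changes $b$ and produces a factor $M^{2a}$. We sum \eqref{far} over dyadic $M\ge M_0$. The remaining low frequencies have bounded derivatives by Bernstein's inequality.
\end{proof}

\subsection{Estimates in the time variable}

For $N\ge1$, $s\ge0$ and a function $f$ of $t$, define
\[
[f]_s=\big\|\min(1,\jb\omega/N)^s\hat f(\omega)\big\|_{L^2}.
\]
This norm is at most $\|f\|_2$ and at most $N^{-s}\|f\|_{H^s}$. Multiplication by a fixed function in $C_c^\infty$ is bounded for it, uniformly in $N$. Part (a) below is a form of the smoothing estimate of Kenig, Ponce and Vega \cite{KPV}.

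\begin{lemma}\label{norms}
The following estimates hold uniformly in $N$.
\begin{itemize}
\item[(a)] If $f$ is supported in a fixed bounded time interval, then
\[
\sup_x\,[\zeta\mathcal Rf(\cdot,x)]_{s+1/2}\le CN^{-1/2}\int[f(\cdot,x)]_s\,dx .
\]
\item[(b)] Let $\zeta\prec\tilde\zeta$, and suppose $[\tilde\zeta v(\cdot,x)]_s\le\varepsilon\jb x^m$ with $\varepsilon\ge N^{-s}$. If $G$ vanishes for $\rho\le\delta$ and $n\ge s+3$, then
\[
\int[\zeta F_G(\cdot,x)]_s\,dx\le C_{s,m}\|G\|_n\,\varepsilon .
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take the Fourier transform in $t$ of $e^{-t}\mathcal Rf$. It is the convolution in $x$ of the transform of $e^{-t}f$ with a Green function of $\frac12\partial_x^2$. The spectral parameter has modulus $\jb\omega$, so this Green function is bounded by $\jb\omega^{-1/2}$. Now apply Minkowski's inequality and $\min(1,\jb\omega/N)^{1/2}\jb\omega^{-1/2}\le N^{-1/2}$.

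(b) For a bounded vector function $g(t)$ we claim that
\begin{equation}\label{moser}
[\zeta\,\Gamma(g)]_s\le C\|\Gamma\|_{C^{\lfloor s\rfloor+2}}\big([\tilde\zeta g]_s+N^{-s}\big).
\end{equation}
Here $C$, and the ball on which the norm of $\Gamma$ is taken, depend on $\|g\|_\infty$. Let $g_N$ be a smooth projection of $\tilde\zeta g$ to frequencies $|\omega|\le2N$. It is uniformly bounded, and
\[
\|\tilde\zeta g-g_N\|_2+N^{-s}\|g_N\|_{H^s}\le C[\tilde\zeta g]_s .
\]
Estimate $\Gamma(\tilde\zeta g)-\Gamma(g_N)$ in $L^2$ by the mean value theorem. For the rest use the Moser estimate \cite[Chapter 2]{BCD},
\[
\|\Gamma(g_N)-\Gamma(0)\|_{H^s}\le C(\|g_N\|_\infty)\|\Gamma\|_{C^{\lfloor s\rfloor+2}}\|g_N\|_{H^s}.
\]
This proves \eqref{moser}.

We apply \eqref{moser} three times, with cutoffs nested between $\zeta$ and $\tilde\zeta$. First, $\rho$ has norm at most $C\varepsilon\jb x^m$, and by convolution so do $\theta$ and $\theta_x$. Second, $(\nabla G)(\rho,\theta,\theta_x)$ has norm at most $C\|G\|_n\varepsilon$, and by \eqref{cone} it vanishes outside a bounded set of $x$. Hence $e^{|x|}V_G[v]/\|G\|_n$ is bounded and has norm at most $C\varepsilon$. The third application is to its product with $v$.
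\end{proof}

\begin{corollary}\label{smooth}
The solution $v$ belongs to $C^5(\R^2)$.
\end{corollary}
\begin{proof}
Consider the assertion that for every $\zeta$ there is $C$ with $[\zeta v(\cdot,x)]_s\le CN^{-s}\jb x^C$ for all $N$ and $x$. It holds for $s=0$. By Proposition \ref{duhamel}(b) and Lemma \ref{norms}, it passes from $s$ to $s+\frac12$ as long as $s+3\le k$. Take $s=7$ and let $N\to\infty$. We find that $\partial_t^av$, $a\le6$, is bounded on compact time intervals, with polynomial growth in $x$.

It follows that $\theta$, $\theta_x$ and the convolution terms in \eqref{V} have locally bounded derivatives up to order six, since spatial derivatives fall on $w$. Now use $v_{xx}=-2iv_t-2F$ and induction on the number of spatial derivatives. The case of one spatial derivative follows by interpolation between zero and two. We obtain $v\in W^{6,\infty}_{\rm loc}\subset C^5$.
\end{proof}

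\section{The construction of radiating nonlinearities}

This section proves the following rigidity statement.

\begin{proposition}\label{rigid}
Let $K_0\in\X$ vanish for $\rho\le\delta$, and let $k\ge10$ and $\eta>0$. There are $K_1,K_2,\ldots\in\X$ with $\sum_{l\ge1}\|K_l\|_k\le\eta$ such that every non-radiating solution for $K=\sum_{l\ge0}K_l\in\X^k$ satisfies
\[
\max_x\rho(t,x)>\delta\quad\Longrightarrow\quad W(t,\cdot)\equiv0 .
\]
\end{proposition}

\subsection{The definition of the ripples}

Fix a real nonzero $H\in C_c^\infty(-1,1)$. Fix also a countable family of real nonzero functions $\chi\in C_c^\infty((\delta,\infty)\times\R)$ such that every nonempty open subset of $(\delta,\infty)\times\R$ contains the support of one of them. Consider the triples $(a,\chi,p)$, where $a\in\{1,2\}$ and $p$ is a polynomial of degree at most two with rational coefficients. List them in a sequence $(a_l,\chi_l,p_l)$ in which each occurs infinitely often, and put
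\begin{equation}\label{Kl}
K_l(\rho,y_1,y_2)=N_l^{-k-1}\chi_l(\rho,y_{a_l})\,H'\big(N_l(\rho-p_l(y_{a_l}))\big).
\end{equation}
We have $\|K_l\|_k\le C_l/N_l$. So $N_l\to\infty$ can be chosen inductively such that $\sum_{l\ge1}\|K_l\|_k\le\eta$ and
\begin{equation}\label{lac}
\Big\|\sum_{l'<l}K_{l'}\Big\|_l\le\log N_l,\qquad \sum_{l'>l}\|K_{l'}\|_1\le N_l^{-k-2}.
\end{equation}

Let $v\ne0$ be a non-radiating solution for $K$. After a boost its velocity is zero, and Section 4 applies. We shall prove that, for both $y=\theta$ and $y=\theta_x$,
\begin{equation}\label{jac}
\mathcal J:=\rho_ty_x-\rho_xy_t=0\qquad\text{on }\{\rho>\delta\}.
\end{equation}
This implies the proposition. Indeed, if $\max\rho(t,\cdot)>\delta$, there is an interval on which $\rho>\delta$ and $\rho_x\ne0$. There \eqref{jac} gives $(\theta_t,\theta_{xt})=(\rho_t/\rho_x)(\theta_x,\theta_{xx})$, so $W=0$. Analyticity extends this to all $x$.

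From now on we suppose that \eqref{jac} fails for one of the two choices of $y$.

\subsection{The choice of a tangency}

Let $I$ be a compact interval whose interior contains a time at which \eqref{jac} fails. The set $\{t\in I,\ \rho\ge\delta\}$ is compact. By Sard's theorem, the critical values of $(t,x)\mapsto(\rho,y)$ on it form a compact null set. The map is open wherever $\mathcal J\ne0$. So we can choose $\chi$ in our family such that $\mathcal J\neq0$ on the compact set
\[
\Omega=\{(t,x):t\in I,\ (\rho,y)\in\supp\chi\},
\]
and such that $\chi(\rho,y)\ne0$ at some point $z$ with time in the interior of $I$. Since $y_x(t,\cdot)$ is analytic and not identically zero, we may assume $y_x(z)\neq0$.

For $p(y)=c_0+c_1y+c_2y^2$ put $\Phi=\rho-p(y)$. A \emph{tangency} is a point of $\Omega$ at which $\Phi=\Phi_x=0$. At such a point $\mathcal J=\Phi_ty_x$, so $\Phi_t\neq0$ and $y_x\ne0$. It is a nondegenerate zero of the map $(\Phi,\Phi_x)$ exactly when $\Phi_{xx}\ne0$.

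The coefficients for which all tangencies are nondegenerate form an open set, by compactness. This set is also dense. To see this, fix $c_2$. The tangencies are then the preimages in $\Omega$ of $(c_0,c_1)$ under the map defined on $\{y_x\ne0\}$ by
\[
c_1=\rho_x/y_x-2c_2y,\qquad c_0=\rho-c_1y-c_2y^2 .
\]
They are nondegenerate when $(c_0,c_1)$ is a regular value, and Sard's theorem applies.

There are real coefficients for which $z$ is a nondegenerate tangency, and this tangency persists under small changes of $p$. We can therefore fix a rational $p$ such that all tangencies are nondegenerate and $\chi(\rho,y)\ne0$ at one of them, say $(t_0,x_0)$.

Shrink $I$ around $t_0$ so that the only tangencies are $(t_0,x_0),\dots,(t_0,x_m)$. Put $d(x)=\min(1,\min_i|x-x_i|)$. We may assume that $|\Phi_t|\ge c>0$ for $t\in I$ and $d(x)\le d_0$, with some $d_0>0$. Let $N=N_l\to\infty$ along the indices of the chosen triple, and set
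\[
\Sigma=\Omega\cap\{|\Phi|\le1/N\}.
\]
For large $N$ we have
\begin{align}
&|\Phi_x|\ge c\,d(x)\quad\text{on }\Sigma\cap\{d\ge N^{-1/2}\},\label{g1}\\
&|\{t:(t,x)\in\Sigma\}|\le C/N\quad\text{if }d(x)\le d_0,\label{g2}\\
&|\Sigma|\le C/N,\qquad \sigma(t):=|\{x:(t,x)\in\Sigma\}|\le CN^{-1/2}.\label{g3}
\end{align}
Here \eqref{g1} holds because nondegeneracy gives $|\Phi|+|\Phi_x|\ge c\,d$ on $\Omega$, and \eqref{g2} follows from the bound on $\Phi_t$. For \eqref{g3}, cover $\Omega\cap\{\Phi=0\}$ by finitely many open rectangles, on each of which either $|\Phi_x|\ge c$ or both $|\Phi_t|,|\Phi_{xx}|\ge c$.

\subsection{Decomposition of the source}

Write $F=F_<+F_l+F_>$, according to the terms of $K$ with index less than, equal to, and greater than $l$. Let $\varphi\in C_c^\infty(-2,2)$ equal one on $[-1,1]$. For $A\ge1$ put
\[
\varphi_A(x)=\sum_{i=0}^m\varphi\big(\sqrt N(x-x_i)/A\big).
\]
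We abbreviate $\|f\|_*=\|f\|_{L^1_xL^2_t}$.

\begin{lemma}\label{split}
Let $\zeta$ be supported in the interior of $I$, and put $g=\zeta\chi(\rho,y)v$. For fixed $A$ and large $N$,
\begin{equation}\label{dec}
N^k\zeta(F_l+F_>)=\mathcal LP+f_1+f_2+f_3,\qquad f_1=\varphi_A\,g\,H''(N\Phi).
\end{equation}
All terms are supported in $I\times\R$, we have $P\in C^2_c(\R^2)$, and
\begin{gather*}
\|P\|_{L^\infty_xL^2_t}\le CN^{-3/2},\qquad \|f_1\|_*\le\frac{CA}N,\qquad \|f_2\|_*\le\frac{C}{AN}+CN^{-3/2},\\
\|f_3\|_*+\|\partial_xf_3\|_*\le CN^{-3/4},
\end{gather*}
with $C$ independent of $A$ and $N$.
\end{lemma}
\begin{proof}
By \eqref{V} and \eqref{Kl},
\[
N^k\zeta F_l=gH''(N\Phi)+O(N^{-1})\mathbf 1_\Sigma+f_3 .
\]
Here $f_3$ is $\zeta v$ times the convolution of $w$ or $w'$ with a function bounded by $C\mathbf 1_\Sigma$. Hence
\[
|f_3|+|\partial_xf_3|\le Ce^{-|x|}\sigma(t)(|v|+|v_x|).
\]
By \eqref{g3}, $\|\sigma\|_2^2\le\|\sigma\|_\infty|\Sigma|\le CN^{-3/2}$. The Cauchy--Schwarz inequality in $x$ gives the bound for $f_3$. The bound for $f_1$ follows from \eqref{g2}.

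Away from the tangencies we solve the equation approximately. Define
\[
P=N^{-2}B\,H(N\Phi),\qquad B=2(1-\varphi_A)\,g\,\Phi_x^{-2},
\]
with $P$ extended by zero outside $\Sigma\cap\{d\ge A/\sqrt N\}$. On that set \eqref{g1} gives
\[
|B|+|B_x\Phi_x|\le Cd^{-2},\qquad |\mathcal LB|\le Cd^{-4}\le CNd^{-2}.
\]
We compute
\[
\mathcal LP=(1-\varphi_A)gH''(N\Phi)+N^{-1}(B\mathcal L\Phi+B_x\Phi_x)H'(N\Phi)+N^{-2}(\mathcal LB)H(N\Phi).
\]
The last two terms are $O(N^{-1}d^{-2})$. By \eqref{g2} and \eqref{g3}, their norm $\|\cdot\|_*$ is at most
\[
CN^{-3/2}\int_{A/\sqrt N}^{d_0}\frac{ds}{s^2}+CN^{-1}|\Sigma|^{1/2}\le\frac C{AN}+CN^{-3/2}.
\]
We collect them in $f_2$, together with the term $O(N^{-1})\mathbf 1_\Sigma$ and with $N^k\zeta F_>$. The latter has norm $O(N^{-2})$ by \eqref{cone} and \eqref{lac}. Finally, $|P|\le CN^{-1}\mathbf 1_\Sigma$ where $d\le d_0$, and $|P|\le CN^{-2}$ elsewhere. Together with \eqref{g2} this gives the bound for $P$.
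\end{proof}

The smoother part $F_<$ is too weak at temporal frequency $N$ to compete with $f_1$.

\begin{lemma}\label{low}
For every $\zeta$ supported in the interior of $I$,
\[
\int[\zeta F_<(\cdot,x)]_{k+2}\,dx\le CN^{-k-5/4}(\log N)^C .
\]
\end{lemma}
\begin{proof}
Put $\varepsilon_s=N^{-s}+N^{-k-5/4}$. For $s=0,\frac12,\dots,k+2$ and every such $\zeta$, we claim that for large $N$
\begin{equation}\label{boot}
[\zeta v(\cdot,x)]_s\le C\jb x^C(\log N)^C\varepsilon_s .
\end{equation}
This is clear for $s=0$. If it holds for $s$, then Lemma \ref{norms}(b) and \eqref{lac} give, for every such $\zeta$,
\begin{equation}\label{boot2}
\int[\zeta F_<(\cdot,x)]_s\,dx\le C(\log N)^C\varepsilon_s .
\end{equation}
Take $\zeta\prec\tilde\zeta$, and apply Lemma \ref{split} with $\tilde\zeta$ and $A=1$. With $u$ as in Proposition \ref{duhamel},
\[
v=\mathcal R(\tilde\zeta F_<)+N^{-k}\big(\mathcal R(f_1+f_2+f_3)-P\big)+u .
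\]
Multiply by $\zeta$ and take the norm $[\,\cdot\,]_{s+1/2}$. By Lemma \ref{norms}(a), the three terms contribute at most
\[
CN^{-1/2}(\log N)^C\varepsilon_s,\qquad CN^{-k-5/4},\qquad C\jb x^CN^{-s-1/2}.
\]
This proves \eqref{boot} for $s+\frac12$. The lemma is \eqref{boot2} with $s=k+2$.
\end{proof}

\subsection{The emitted wave}

Take $\Psi$ as in \eqref{Psi} with $b\in C_c^\infty(0,\infty)$, and put
\[
\psi(t,x)=\Psi_{\sqrt N}(t-t_0,x-x_0).
\]
The temporal frequencies of $\psi$ are comparable to $N$, and $\|\psi\|_{L^\infty_xL^2_t}\le C$ by Plancherel's theorem. Also $\psi=N^{-1/2}\partial_x\tilde\psi$, where $\tilde\psi$ obeys the same bound.

Let $\zeta$ be supported in the interior of $I$ and equal to one near $t_0$. Proposition \ref{duhamel}(a) and Lemma \ref{low} yield
\[
N^{k+1}\iint\zeta(F_l+F_>)\bar\psi\,dx\,dt\longrightarrow0 .
\]
Insert \eqref{dec}. The term $\mathcal LP$ contributes zero because $\mathcal L\psi=0$. The term $f_3$ contributes $O(N^{-1/4})$ after an integration by parts in $x$. Using the bound for $f_2$, we get
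\begin{equation}\label{small}
\limsup_{N\to\infty}\Big|N\iint f_1\bar\psi\,dx\,dt\Big|\le\frac CA .
\end{equation}

Near the $i$th tangency write $t=t_0+\tau/N$ and $x=x_i+X/\sqrt N$. On the support of $f_1$ we have $|X|\le2A$ and $|\tau|\le C_A$. For $i\ne0$ the contribution to \eqref{small} tends to zero, since $\Psi(\tau,X+\sqrt N(x_i-x_0))\to0$ uniformly on this set. For $i=0$,
\[
N\Phi\to\alpha_1\tau+\alpha_2X^2,\qquad \alpha_1=\Phi_t(t_0,x_0)\neq0,\quad \alpha_2=\tfrac12\Phi_{xx}(t_0,x_0)\ne0 .
\]
Hence $N\iint f_1\bar\psi\to g(t_0,x_0)\,\mathcal I_A$, where
\[
\mathcal I_A=\iint\varphi(X/A)\,H''(\alpha_1\tau+\alpha_2X^2)\,\overline{\Psi(\tau,X)}\,d\tau\,dX .
\]
Since $g(t_0,x_0)\ne0$, \eqref{small} forces $\mathcal I_A\to0$ as $A\to\infty$.

We now compute this limit. Put $\lambda=\xi^2/(2\alpha_1)$ and $\mathcal H(\lambda)=\int H''(s)e^{i\lambda s}ds$. Integration in $\tau$ gives
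\[
\mathcal I_A=\frac1{|\alpha_1|}\int\overline{b(\xi)}\,\mathcal H(\lambda)\int\varphi(X/A)e^{-i\lambda\alpha_2X^2-iX\xi}\,dX\,d\xi .
\]
The inner integral converges, uniformly on $\supp b$, to the Fresnel integral
\[
\Big(\frac{\pi}{i\lambda\alpha_2}\Big)^{1/2}e^{i\xi^2/(4\lambda\alpha_2)}\neq0 .
\]
As $b$ is arbitrary, $\mathcal H$ must vanish on a half-line. This is impossible, because $\mathcal H$ is a nonzero entire function. The contradiction proves \eqref{jac}, and with it Proposition \ref{rigid}. \qed

\section{Long time asymptotics for the generic NLS equation}

\begin{theorem}\label{liouville}
For every $\ell>0$ and $\gamma>1$ there is a dense $G_\delta$ set $\mathcal G\subset\X$ such that, for $K\in\mathcal G$, every nonzero non-radiating $H^1$ solution of \eqref{nls} is a solitary wave.
\end{theorem}
\begin{proof}
Let $\mathcal B_n$ be the set of $K\in\X^2$ that admit a non-radiating solution $v$ with
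\[
\|v(0)\|_{H^1}\le n,\qquad |W(0,0)|\ge1/n .
\]
Both conditions pass to the limit in Lemma \ref{compact}, and the second makes the limit nonzero. By Proposition \ref{profiles}(a), $\mathcal B_n$ is closed in $\X^2$.

Suppose that $\mathcal B_n$ contains a nonempty open subset $\mathcal O$ of $\X$. For $K\in\X$, the functions $(1-\varphi(\rho/\delta))K$ converge to $K$ in $\X$ as $\delta\to0$. So $\mathcal O$ contains some $K_0$ that vanishes for $\rho\le\delta$. By \eqref{W},
\[
|W(0,0)|\le C\|\rho(0)\|_\infty\|v(0)\|_{H^1}^2 ,
\]
with $C=C(\ell)$. We decrease $\delta$ so that $C\delta n^2<1/n$.

Choose $k\ge10$ and $\eta>0$ such that $\mathcal O$ contains all $K\in\X$ with $\|K-K_0\|_k\le\eta$. Apply Proposition \ref{rigid}. The partial sums of its series lie in $\mathcal O$, so the sum lies in $\mathcal B_n$. Let $v$ be a corresponding solution. If $\max\rho(0)>\delta$, then $W(0,0)=0$. Otherwise $|W(0,0)|<1/n$. Both cases are impossible.

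Thus each $\mathcal B_n\cap\X$ is closed and nowhere dense in $\X$. By Baire's theorem, $\mathcal G=\X\setminus\bigcup_n\mathcal B_n$ is a dense $G_\delta$ set. Space-time translates of a non-radiating solution are non-radiating. So for $K\in\mathcal G$ every such solution has $W\equiv0$, and Lemma \ref{criterion} applies.
\end{proof}

\begin{theorem}[Soliton resolution]\label{main}
Let $K\in\mathcal G$, and let $q$ solve \eqref{nls}--\eqref{data} with any $q_0\in H^1(\R)$. For each $t>0$ there is a finite, possibly empty, family of solitary waves
\[
S_i^t(x)=e^{i(\vartheta_i+c_ix)}Q_i(x-x_i),\qquad 1\le i\le J(t),
\]
with parameters and profiles depending on $t$ and $Q_i$ as in \eqref{sol}, such that
\begin{equation}\label{resolution}
q(t)=\sum_{i=1}^{J(t)}S_i^t+r(t)
\end{equation}
and the following hold as $t\to+\infty$.
\begin{itemize}
\item[(a)] The remainder disperses: $\|r(t)\|_{L^p}\to0$ for $2<p\le\infty$.
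\item[(b)] The terms separate: $\sum_{i\ne i'}\|S_i^tS_{i'}^t\|_{L^1}+\sum_i\|S_i^tr(t)\|_{L^1}\to0$.
\item[(c)] The norms decouple: $\|q(t)\|_{H^1}^2-\sum_i\|S_i^t\|_{H^1}^2-\|r(t)\|_{H^1}^2\to0$.
\end{itemize}
All velocities $c_i$ are atoms of the measure $\nu_+$ of Proposition \ref{velocity}. The same statement holds as $t\to-\infty$, with $\nu_-$.
\end{theorem}
\begin{proof}
Let $\mathcal S$ be the set of values at time zero of the limit profiles of $q$. It is translation invariant. By Proposition \ref{profiles}(b) and Theorem \ref{liouville}, it consists of solitary waves whose velocities are atoms of $\nu_+$.

For a finite family in $\mathcal S$, define $r$ by \eqref{resolution}, and add $\|r\|_\infty$ to the absolute values of the quantities in (b) and (c). Let $e(t)$ be the infimum of this sum over all finite families. It suffices to show $e(t)\to0$. The other exponents in (a) then follow by interpolation, since (c) bounds $r$ in $L^2$.

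Let $t_n\to\infty$ and $\epsilon>0$. We pass to subsequences freely. Suppose we have found $J\ge0$ mutually diverging sequences $x_n^i$ such that
\[
q(t_n,\cdot+x_n^i)\rightharpoonup S_i\in\mathcal S\ \text{ in }H^1,\qquad \|S_i\|_{H^1}\ge\epsilon .
\]
Put $r_n=q(t_n)-\sum_iS_i(\cdot-x_n^i)$. Each $r_n(\cdot+x_n^i)$ tends to zero weakly in $H^1$, and hence locally uniformly. Therefore the quantities in (b) and (c) tend to zero for this family. In particular $J\le E^2/\epsilon^2$.

If $\limsup\|r_n\|_\infty>\epsilon$, choose $x_n^{J+1}$ with $|r_n(x_n^{J+1})|>\epsilon$. This sequence diverges from all the earlier ones. So $r_n(\cdot+x_n^{J+1})$ and $q(t_n,\cdot+x_n^{J+1})$ have a common weak limit $S_{J+1}$, with $\|S_{J+1}\|_{H^1}\ge|S_{J+1}(0)|\ge\epsilon$. It belongs to $\mathcal S$ by Lemma \ref{compact}.

The process stops after finitely many steps, and then $\liminf e(t_n)\le\epsilon$. Since $t_n$ and $\epsilon$ were arbitrary, $e(t)\to0$. For negative times, apply the result to $\overline{q(-t,x)}$.
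\end{proof}

\begin{remark}
For $\gamma<2$, every neighborhood of the cubic equation in $\X$ meets $\mathcal G$. The cubic equation itself is not in $\mathcal G$. The breather with data $2\operatorname{sech}x$ \cite{SY} violates the conclusion of Theorem \ref{main}. The double pole soliton, which appears in the leading term of \cite{WCF}, satisfies \eqref{nonrad} and so violates the conclusion of Theorem \ref{liouville}. For $K\in\mathcal G$ there are no breathers, and a group of solitons that separates sublinearly in one time direction must have mass travelling at another velocity in at least one time direction.
\end{remark}

\begin{remark}
If $\mathcal E(q_0)<0$, then $\|q(t)\|_\infty$ is bounded below, because $|K|\le C\rho^\gamma$ along the solution. Hence $J(t)\ge1$ for large $t$. If $\gamma\ge3$, then $J(t)$ is bounded for large $t$. Indeed, a solitary wave at rest has $T=0$, so
\[
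\|Q'\|_2^2=\int\Pi\,dx\le C\|Q\|_6^6\le C\|Q\|_2^4\|Q'\|_2^2 .
\]
This bounds the mass of each $Q_i$ from below.
\end{remark}

\begin{remark}\label{scope}
The results of Section 3 hold for every $K$, but the set $\mathcal G$ is not explicit. The proof uses the freedom to perturb $K$ in $\theta$ and $\theta_x$, and to alter it by $o(\rho^\gamma)$ near $\rho=0$. It therefore does not settle the conjecture for a prescribed nonlinearity, or within the purely local class $K=K(\rho)$. Also, the remainder in \eqref{resolution} decays in the sense of (a). We do not identify it with a free or modified free wave, and we do not prove that the profiles $Q_i$ converge.
\end{remark}

\end{document}
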